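\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sms}{\setminus}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\BD}{BD}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
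\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Weighted badly approximable matrices]
{Weighted Badly Approximable Matrices\\ and\\ Singular Perturbations of Transfer Operators\\ on Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hausdorff dimension of the set of $\kappa$-badly approximable matrices tends to its maximal value as $\kappa\to0$. The rate was found by Hensley for numbers and by Simmons for matrices with equal weights, where the underlying expansion is conformal. For general weights even its order of magnitude has been unknown.

We solve this problem for all weights. For small $\kappa$ we prove that the codimension is \emph{exactly} an escape rate divided by the top Lyapunov exponent, and we compute this escape rate with error $O(\kappa^2\log(1/\kappa))$. For small $\kappa$ it also follows that the Hausdorff, packing and box dimensions coincide and depend continuously on $\kappa$.

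The exact formula holds for $\R$-diagonalizable translations on finite-volume quotients of simple Lie groups, for every hole with compact complement, thin boundary and small enough escape rate. Our first ingredient is the treatment of a hole as a singular perturbation of the transfer operator, modelled on the work of Pollicott and Urba\'nski on conformal systems. The second is a smoothing estimate for the stable and strongest unstable directions, which takes the place of both conformality and the spectral gap.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a map $T:X\to X$ preserve a probability measure $\mu$, and let $K\subset X$ be closed. Regard $X\sms K$ as a hole, and discard each orbit when it first falls in. The points that are left after $n$ steps, and those that are left forever, form the sets
$$
S_n:=\bigcap_{k=0}^{n-1}T^{-k}K,\qquad S_\infty:=\bigcap_{k\ge0}T^{-k}K .
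$$
The effect of the hole can be measured by the \emph{escape rate}
\begin{equation}\label{rho}
\rho:=-\limsup_{n\to\infty}\frac1n\log\mu(S_n),
\end{equation}
or by the Hausdorff dimension $\HD(S_\infty)$ of the survivor set.

For conformal expanding systems the behavior of both quantities for small holes is known. Bunimovich and Yurchenko \cite{BY} and Keller and Liverani \cite{KL2} studied the first, and Ferguson and Pollicott \cite{FP} studied both. Pollicott and Urba\'nski \cite{PU} extended this to countable alphabets and to many non-uniformly expanding conformal maps. Their scheme, built on \cite{KL1} and \cite{FP}, has three steps. The hole is viewed as a singular perturbation of the transfer operator, and is controlled by integral rather than uniform norms. A thin boundary condition reconciles the shape of the hole with the dynamics. Finally, the loss of dimension is found by dividing the escape rate by the Lyapunov exponent.

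In this paper we carry that scheme over to a problem in number theory whose dynamics is neither conformal nor hyperbolic. Let $d=d_1+d_2$, and fix positive weights $w_1,\dots,w_d$ with $\sum_{i\le d_1}w_i=\sum_{i>d_1}w_i=1$. For $p\in\R^{d_1}$ and $q\in\R^{d_2}$ put
$$
\|p\|_+:=\max_i|p_i|^{1/w_i},\qquad \|q\|_-:=\max_j|q_j|^{1/w_{d_1+j}} .
$$
Given $\kappa>0$ and a real $d_1\times d_2$ matrix $Y$, consider the inequality
\begin{equation}\label{dioph}
\|Yq+p\|_+\,\|q\|_-<\kappa,\qquad p\in\Z^{d_1},\ q\in\Z^{d_2}\sms\{0\}.
\end{equation}
Let $\Bad(\kappa)$ be the set of $Y$ for which \eqref{dioph} has no solution, and let $\Bad^*(\kappa)$ be the set of $Y$ for which it has only finitely many.

The simplest case is $d_1=d_2=1$. Improving on Kurzweil \cite{Ku}, Hensley \cite{He} showed that the codimension is then $6\kappa/\pi^2+O(\kappa^2\log(1/\kappa))$. In higher dimensions, bounds were given by Weil \cite{We} and by Broderick and Kleinbock \cite{BK}. For \emph{equal} weights, Simmons \cite{Si} proved that
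\begin{equation}\label{simmons}
d_1d_2-\HD(\Bad^*(\kappa))=\frac{2^{d-1}}{\zeta(d)}\,\frac{d_1d_2}{d}\,\kappa+o(\kappa).
\end{equation}
For general weights, Kleinbock and Mirzadeh \cite{KMi1} showed that the codimension of $\Bad(\kappa)$ is at least a constant times $\kappa/\log(1/\kappa)$. They conjectured that the logarithm can be removed \cite[Section 9.1]{KMi1}, and remarked that the method of \cite{Si} does not seem to extend to weights. The weighted analogue of \eqref{simmons} was recently listed as open by Yang and Zhu \cite{YZ}, even for $d_2=1$. So was the continuity of the dimension in $\kappa$, a question of Simmons \cite[Section 1.3]{Si} which for $d=2$ is a theorem of Moreira \cite{Mo}. For equal weights and $d_2=1$, Koivusalo and Ward \cite{KW} showed that the packing and Hausdorff codimensions agree up to a constant factor.

Our main result is the following. We write $\PD$ and $\BD$ for packing and box dimension.

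\begin{thm}\label{A}
Let $d\ge3$, let the weights be arbitrary, and put
$$
\chi:=\max_{i\le d_1}w_i+\max_{i>d_1}w_i,\qquad I:=[0,1]^{d_1\times d_2}.
$$
There are $\kappa_0,C>0$ and a continuous function $\rho:(0,\kappa_0)\to(0,\infty)$ such that the following hold for all $\kappa\in(0,\kappa_0)$.
\begin{itemize}
\item[(a)] For every $R\ge1$, the set of $Y\in I$ for which \eqref{dioph} has no solution with $\|q\|_-\le R$ has Lebesgue measure between $C^{-1}R^{-\rho(\kappa)}$ and $CR^{-\rho(\kappa)}$.
\item[(b)] The Hausdorff and packing dimensions of $\Bad(\kappa)$ and of $\Bad^*(\kappa)$, and the box dimension of $\Bad(\kappa)\cap I$, are all equal to
$$
d_1d_2-\frac{\rho(\kappa)}{\chi}.
$$
\item[(c)] $\displaystyle \rho(\kappa)=\frac{2^{d-1}}{\zeta(d)}\,\kappa+O\Big(\kappa^2\log\frac1\kappa\Big)$.
\end{itemize}
\end{thm}

For instance, for simultaneous approximation in the plane with weights $w_1\ge w_2$,
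$$
\HD(\Bad(\kappa))=2-\frac{4\kappa}{\zeta(3)(1+w_1)}+O\Big(\kappa^2\log\frac1\kappa\Big).
$$
Theorem~\ref{A} settles the problem of first-order asymptotics, and with it the conjecture of Kleinbock and Mirzadeh for $\Bad(\kappa)$. It answers the continuity question for small $\kappa$; we prove nothing about large $\kappa$. The exact formula, the continuity and the error term appear to be new even for equal weights.

Part (b) comes from a general theorem. Let $G$ be a connected simple Lie group with finite center, $\Gamma$ a lattice in $G$, and $\mu$ the invariant probability measure on $X=G/\Gamma$. Let $T$ be the translation by $a=\exp\xi$, where $\xi\ne0$ and $\ad\xi$ is diagonalizable over $\R$, and let $\chi$ be the largest eigenvalue of $\ad\xi$. Thin boundary is defined in Section~\ref{S3}; here it refers to the full unstable subgroup.

\begin{thm}\label{B}
There is $\gamma=\gamma(G,\Gamma,a)>0$ such that if $K\subset X$ is a compact set with thin boundary and escape rate $\rho<\gamma$, then
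$$
\HD(S_\infty)=\BD(S_\infty)=\dim X-\frac\rho\chi .
$$
\end{thm}

Such a formula should not be taken for granted outside the conformal setting. On Bedford--McMullen carpets, the Hausdorff and box dimensions of survivor sets are governed by different escape rates \cite{FJR}. Earlier work on general homogeneous spaces gave lower bounds for the codimension \cite{Ka,KMi1,KMi2}. For a flow avoiding a ball $B$ of radius $r$ in a compact quotient, these are of order $\mu(B)/\log(1/r)$. Our last result removes the logarithm in the present setting, and gives the counterpart of the dimension formula of \cite{FP,PU}. The metric is specified in Section~\ref{S2}, and $\mathfrak B$ is the unit ball of the Lie algebra.

\begin{cor}\label{Cor}
Let $X$ be compact, $z\in X$ and $K=X\sms B(z,r)$. Then
$$
\lim_{r\to0}\frac{\dim X-\HD(S_\infty)}{\mu(B(z,r))}=
\begin{cases}
\dfrac1\chi&\text{if $z$ is not periodic,}\\[3mm]
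\dfrac1\chi\Big(1-\dfrac{\vol(\mathfrak B\cap\Ad(a^{-p})\mathfrak B)}{\vol\mathfrak B}\Big)&\text{if $z$ has least period $p$.}
\end{cases}
$$
\end{cor}

Let us explain what has to be added to the scheme of \cite{PU}. There are two difficulties. First, the map $a$ has neutral directions, and we have no Banach space to which the stability theorem of \cite{KL1} could be applied. Second, the formula with the \emph{largest} exponent asserts that all the loss of dimension occurs along the strongest unstable subgroup $N$. Averaging along $N$ must therefore turn the natural measure on $S_\infty$ into one of full dimension.

Theorem~\ref{stab} deals with both. It says that the $N$-averages of the indicator function of $S_n$ equidistribute exponentially fast in $L^2$, with an error measured \emph{relative} to the probability of survival. The reason is that $S_n$ is almost invariant under the stable subgroup, and this subgroup together with $N$ generates $G$.

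The smoothing lemma behind this goes back to Ricci and Stein \cite{RS}; see also \cite{CNSW}. The use of non-integrability to damp high frequencies is in the spirit of Dolgopyat \cite{Do}. The principle that a varying strong direction forces the expected dimension appears in work of Ledrappier and Xie \cite{LX} and of Rapaport \cite{Ra}. Effective equidistribution was brought to this circle of problems in \cite{KM1,BK,Ka,KMi1}.

Part 1 contains the perturbation theory, Part 2 the dimension formula, and Part 3 the two applications.

\part{Singular Perturbations on Homogeneous Spaces}

\section{The Unperturbed System; Preliminaries}\label{S2}

Let $G,\Gamma,X,\mu,a,\xi,\chi$ be as in Theorem~\ref{B}. The spectrum of $\ad\xi$ on the Lie algebra $\fg$ is symmetric about $0$. Let $\chi_0$ be its least positive element, and put $\theta:=e^{-\chi_0}$. Let $\fh^+$ and $\fh^-$ be the sums of the eigenspaces with positive and with negative eigenvalues, and let $\fn$ be the eigenspace of $\chi$. Fix an $\ad\xi$-invariant subalgebra $\fp$ with
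$$
\fn\subset\fp\subset\fh^+,\qquad D:=\dim\fp .
$$
The corresponding connected subgroups are $H^\pm$, $N$ and $P$. We identify $P$ with $\fp$ through the exponential map. Haar measure on $P$ then becomes Lebesgue measure. Since $\fn$ is central in $\fh^+$, the group $N$ acts on $\fp$ by ordinary translations.

Fix an inner product on $\fg$ for which the eigenspaces are orthogonal. It defines a right-invariant metric on $G$ and a metric on $X$. Let $G_r$ be the closed $r$-ball about the identity. Let $P_r,N_r,H^-_r\subset G_r$ be the exponentials of the closed $r$-balls in $\fp,\fn,\fh^-$. Put
$$
Q:=P_1,\qquad Q_k:=a^{-k}Qa^k\quad(k\in\Z).
$$
The sets $Q_kx$ will play the role of cylinders of length $k$. The $Q_k$ are symmetric and decrease with $k$, and for some fixed $\ell_*\ge0$,
\begin{equation}\label{Qk}
QQ\subset Q_{-\ell_*},\qquad P_{e^{-\chi k}}\subset Q_k\subset P_{\theta^k}\quad(k\ge0).
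\end{equation}

For a bounded measurable function $\vp$ on $X$, $y\in X$ and $g\in G$, put
$$
\nu_y(\vp):=\frac1{\Leb Q}\int_Q\vp(uy)\,du,\qquad
\|\vp\|_*:=\sup_{y\in X}\nu_y(|\vp|),\qquad \tau_g\vp(x):=\vp(gx).
$$
For a set $W$ we write $\|W\|_*:=\|1_W\|_*$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\mu$. The norm $\|\cdot\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant. We let $\inj(y)$ be the minimum of $1$ and the injectivity radius at $y$. It changes by at most a bounded factor when $y$ is moved by a bounded element of $G$.

\smallskip
\noindent\emph{Constants.} The letter $C$ and the symbol $O(\cdot)$ denote constants that depend only on $G,\Gamma,a,P$ and on fixed auxiliary choices. A parameter $L\ge3$ will measure the complexity of the hole, and
$$
x\lesssim y\quad\text{means}\quad x\le CL^Cy .
$$

We need two known facts about the closed system. The first is decay of matrix coefficients; see \cite[Corollary 2.4.4]{KM1} and \cite[pp.~284--285]{KS}. It is usually stated with Sobolev norms, and the Lipschitz form follows by mollification.

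\begin{fact}\label{decay}
There is $c_0>0$ such that for all $g\in G$ and all bounded Lipschitz $\psi$ with $\mu(\psi)=0$,
$$
|\mu(\psi\cdot\tau_g\psi)|\le C\|\Ad g\|^{-c_0}\|\psi\|_{\Lip}^2 .
$$
\end{fact}

The second is effective equidistribution. We \emph{assume} throughout that, for some $c_0>0$,
\begin{equation}\label{EE}
|\nu_y(\psi\circ a^s)-\mu(\psi)|\le C\inj(y)^{-C}e^{-c_0s}\|\psi\|_{\Lip}
\end{equation}
for all $y\in X$, all $s\ge0$ and all bounded Lipschitz $\psi$. We use the same $c_0\le1/2$ in both places.

\begin{fact}\label{EEP}
Condition \eqref{EE} holds for $P=H^+$, and for the group $P$ of Section~\ref{S7}.
\end{fact}

Indeed, Kleinbock and Mirzadeh \cite{KMi1}, following \cite{KM1,KM2}, prove the following for both groups (their property (EEP)). There are $\lambda>0$ and $\ell$ such that, for $s\ge C(1+\log(1/\inj y))$, smooth $\psi$, and smooth $f$ supported in the unit ball of $P$,
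$$
\Big|\int_Pf(u)\psi(a^suy)\,du-\mu(\psi)\int_P f\Big|\le Ce^{-\lambda s}\|f\|_{C^\ell}\max\big(\|\psi\|_{C^1},\|\psi\|_{W^{\ell,2}}\big).
$$
Mollifying $\psi$ and $1_Q$ at a scale that is a small power of $e^{-s}$ gives \eqref{EE} for these $s$. For smaller $s$, \eqref{EE} is trivial.

The next lemma replaces conditioning on cylinders.

\begin{lem}\label{avg}
Let $W\subset X$ and $\vp\ge0$ be measurable, let $k\ge0$ and $y\in X$.
\begin{itemize}
\item[(a)] $\displaystyle\int_W\vp\circ a^k\,d\mu\le\int_{Q_kW}\nu_{a^kx}(\vp)\,d\mu(x)\le\mu(Q_kW)\|\vp\|_*$. In particular $\|\vp\|_1\le\|\vp\|_*$.
\item[(b)] For compact $U\subset P$,
$$
\int_U1_W(uy)\vp(a^kuy)\,du\le\|\vp\|_*\Leb\{u\in QU:uy\in Q_kW\}.
$$
In particular $\|1_W\cdot\vp\circ a^k\|_*\le C\|Q_kW\|_*\|\vp\|_*$.
\item[(c)] For compact $U\subset G$, $\ \displaystyle\int_U\vp(a^kgy)\,dg\le\vol(Q_kU)\|\vp\|_*$.
\end{itemize}
\end{lem}

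\begin{proof}
In (a), replace the variable $x$ by $u'x$ and average over $u'\in Q_k$. We have $1_W(u'x)\le1_{Q_kW}(x)$, and the average of $\vp(a^ku'x)$ is $\nu_{a^kx}(\vp)$. The same substitution on $P$ and on $G$ gives (b) and (c). For the last claim in (b), cover $QQ$ by boundedly many right translates of $Q$.
\end{proof}

Fix smooth even probability densities $\omega_+$ on $\fn$ and $\omega_-$ on $\fh^-$, supported in the unit balls. For $r>0$ define
$$
E_r\vp(x):=\int_{\fn}\vp(\exp(rv)x)\,\omega_+(v)\,dv,\qquad
F_r\vp(x):=\int_{\fh^-}\vp(\exp(rv)x)\,\omega_-(v)\,dv,
$$
and put $E:=E_1$. These are self-adjoint contractions of $L^2(\mu)$, and
\begin{equation}\label{Er}
E_r(\vp\circ a^k)=(E_{re^{\chi k}}\vp)\circ a^k,\qquad
\|E_R\vp-E_RE_r\vp\|_\infty\le C\frac rR\|\vp\|_\infty .
\end{equation}

Call $\nu$ a \emph{test measure} if either $\nu=\mu$, or $\nu=\nu_y$ with $\inj(y)\ge1/L$. For $s\ge0$ define the probability measure
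$$
\nu^s(\vp):=\nu\big(E(\vp\circ a^s)\big).
$$
Since $N$ is central in $P$, the measure $\nu_y(E\,\cdot)$ is an average of measures $\nu_{uy}$ with $u\in N_1$. Hence \eqref{EE}, Lemma~\ref{avg} and Jensen's inequality give
\begin{equation}\label{nus}
\begin{gathered}
|\nu^s(\psi)-\mu(\psi)|\lesssim e^{-c_0s}\|\psi\|_{\Lip},\qquad \nu^s(|\vp|)\le C\|\vp\|_*,\\
\|E(\vp\circ a^s)\|^2_{L^2(\nu)}\le\nu^s(\vp^2).
\end{gathered}
\end{equation}

\begin{lem}\label{Neq}
There is $\eta\in(0,c_0/2]$ such that for all test measures $\nu$, all $s\ge0$ and all bounded Lipschitz $\psi$,
$$
\|E(\psi\circ a^s)-\mu(\psi)\|_{L^2(\nu)}\lesssim e^{-2\eta s}\|\psi\|_{\Lip}.
$$
\end{lem}

\begin{proof}
Assume that $\mu(\psi)=0$ and $\|\psi\|_{\Lip}\le1$, and let $R\ge1$. For $v\in\fn$ we have $\Ad(\exp v)\xi=\xi-\chi v$, so $\|\Ad\exp v\|\ge\|v\|/C$. Fact~\ref{decay} therefore gives $\mu((E_R\psi)^2)\le CR^{-c_0}$. Since $\Ad\exp v$ is a polynomial in $v$, we also have $\|(E_R\psi)^2\|_{\Lip}\le CR^C$. By \eqref{Er} and \eqref{nus},
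$$
\|E(\psi\circ a^s)\|_{L^2(\nu)}^2\le CR^2e^{-2\chi s}+2\nu^s\big((E_R\psi)^2\big)\lesssim R^2e^{-2\chi s}+R^{-c_0}+R^Ce^{-c_0s}.
$$
Take $R$ to be a small power of $e^s$.
\end{proof}

The last lemma of this section is a version of the smoothing principle of \cite{RS}. We include the proof, since we need the dependence on $r$.

\begin{lem}\label{smooth}
There are an integer $p\ge1$ and constants $\beta,C_0>0$ such that for all $r,\delta\in(0,1]$, all $v\in\fg$ with $\|v\|\le\delta$, and all $\vp\in L^1(\mu)$,
$$
\big\|(F_rE_r^2F_r)^p(\tau_{\exp v}\vp-\vp)\big\|_1\le Cr^{-C_0}\delta^\beta\|\vp\|_1 .
$$
\end{lem}

\begin{proof}
The space $\fn$ is annihilated by $\ad\fh^+$ and is preserved by the centralizer of $\xi$. By the Poincar\'e--Birkhoff--Witt theorem, the smallest $\ad\fh^-$-invariant subspace containing $\fn$ is thus an ideal. As $\fg$ is simple, this ideal is $\fg$. Hence $N$ and $H^-$ generate $G$.

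We can write
$$
(F_rE_r^2F_r)^p\vp(x)=\int\vp(\Psi(z)x)\,w(z)\,dz .
$$
Here $z$ ranges over $(\fh^-\times\fn\times\fn\times\fh^-)^p$, and $\Psi(z)$ is the product of the exponentials of its components. The probability density $w$ is supported in a fixed compact set and satisfies $\|w\|_{C^1}\le Cr^{-C_0}$.

As $p$ grows, the images of the maps $\Psi$ exhaust $G$. By Sard's theorem we may fix $p$ so that $\Psi$ has a regular point. Trivialize the tangent bundle of $G$ by right-invariant vector fields. Then some maximal minor $j(z)$ of $d\Psi$ is a nonzero real analytic function. So, on our compact set, $\Leb\{|j|\le t\}\le Ct^{\beta'}$ for some $\beta'>0$.

For $0<t\le1$ let $w_t:=w\cdot\varsigma(j/t)$, where $0\le\varsigma\le1$ is a fixed smooth function equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $[-1,1]$. Then $\int|w-w_t|\le Cr^{-C_0}t^{\beta'}$. By Cramer's rule, the right-invariant field $v$ lifts through $\Psi$ to a field $Z=Z_0/j$, where $\|Z_0\|_{C^1}\le C\delta$ on the compact set. For $\phi\in C^1_c(G)$ put $\phi_\lambda(g):=\phi(\exp(\lambda v)g)$. Integration by parts gives
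$$
\Big|\frac d{d\lambda}\int\phi_\lambda(\Psi(z))\,w_t\,dz\Big|
=\Big|\int\phi_\lambda(\Psi(z))\operatorname{div}(w_tZ)\,dz\Big|\le Cr^{-C_0}\delta t^{-2}\|\phi\|_\infty .
$$
So the measure $\Psi_*(w\,dz)$ and its left translate by $\exp v$ differ in total variation by at most $Cr^{-C_0}(\delta t^{-2}+t^{\beta'})$. Take $t=\delta^{1/3}$.
\end{proof}

\section{Singular Perturbations I: Inequalities at the Boundary of the Hole}\label{S3}

For $K\subset X$ let $\partial_rK$ be the set of $x$ such that $G_rx$ meets both $K$ and $X\sms K$. Define $\partial^P_rK$ in the same way, with $P_r$ in place of $G_r$.

\begin{dfn}\label{thin}
A nonempty compact set $K\subset X$ is \emph{$L$-regular} if
\begin{itemize}
\item[(K1)] $\inj(x)\ge1/L$ for all $x\in K$;
\item[(K2)] $\mu(\partial_rK)\le Lr$ for all $r>0$;
\item[(K3)] $\|\partial_r^PK\|_*\le Lr$ for all $r>0$.
\end{itemize}
We say that $K$ has \emph{thin boundary} if it is $L$-regular for some $L$.
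\end{dfn}

An $L$-regular set is $L'$-regular for every $L'\ge L$. We use this freely to treat $\nu_y$ as a test measure whenever $y$ lies at a bounded distance from $K$.

From now on $K$ is $L$-regular. The transfer operator of $a$ is $\vp\mapsto\vp\circ a^{-1}$, and its singular perturbation is $\vp\mapsto(1_K\vp)\circ a^{-1}$. We work with the dual of the latter,
$$
\mathcal L\vp:=1_K\cdot\vp\circ a,\qquad f_n:=\mathcal L^n1=1_{S_n}.
$$
For $n\le0$ put $S_n:=X$ and $f_n:=1$.

Let $\gamma\in(0,\chi_0/4]$. Its value will be fixed in the next section, and no constant or exponent in this section depends on it. For $n\in\Z$ define
$$
m_n:=\mu(S_n),\quad M_n:=\|S_n\|_*,\quad
\Lambda_n:=\sup_{k\ge0}e^{-\gamma k}m_{n-k},\quad V_n:=\sup_{k\ge0}e^{-\gamma k}M_{n-k}.
$$
We have $m_n\le M_n\le V_n\le1$, and for $k\ge0$,
\begin{equation}\label{V}
f_n\le f_{n-k}\circ a^k,\qquad V_{n-k}\le e^{\gamma k}V_n,\qquad \Lambda_{n-k}\le e^{\gamma k}\Lambda_n .
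\end{equation}

We first show that $S_k$ is nearly a union of cylinders. For $k,s\ge0$ let
$$
\Delta_{k,s}:=\{x\in X:\ Q_{k+s}x\text{ meets both }S_k\text{ and }X\sms S_k\}.
$$

\begin{lem}\label{bdry}
There is an integer $\ell_0=O(\log L)$, $\ell_0\ge 0$, such that for all $k,s\ge0$,
$$
\|Q_kQ_kS_k\|_*\le2V_{k-\ell_0}\lesssim V_k,\qquad \|\Delta_{k,s}\|_*\lesssim\theta^sV_k .
$$
\end{lem}

\begin{proof}
Let $x\in\Delta_{k,s}$, and let $i<k$ be the least index with $a^iQ_{k+s}x\not\subset K$. Then $x\in S_i$, and $Q_{k+s-i}a^ix$ meets both $K$ and its complement. By \eqref{Qk}, $a^ix\in\partial^P_{\theta^{k+s-i}}K$. Lemma~\ref{avg}(b) and (K3) give
\begin{equation}\label{rec}
\|\Delta_{k,s}\|_*\le CL\theta^s\sum_{i=0}^{k-1}\theta^{k-i}\|Q_iS_i\|_* .
\end{equation}

Let $\ell\ge0$ and put $b_k:=\|Q_{k+\ell}S_k\|_*$, so that $b_k=V_k=1$ for $k\le0$. We have $Q_{k+\ell}S_k\subset S_k\cup\Delta_{k,\ell}$ and $\|Q_iS_i\|_*\le b_{i-\ell}$. If $b_i\le2V_i$ for all $i<k$, then \eqref{rec} and \eqref{V} yield
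$$
b_k\le V_k+2CL(\theta e^\gamma)^\ell\,V_k\sum_{j\ge1}(\theta e^\gamma)^j .
$$
Since $\theta e^\gamma\le\theta^{1/2}$, the right side is at most $2V_k$ for a suitable $\ell=O(\log L)$. By induction, $b_k\le2V_k$ for all $k$.

Put $\ell_0:=\ell+\ell_*$. The first claim follows from $Q_kQ_kS_k\subset Q_{k-\ell_*}S_{k-\ell_0}$. Substituting it into \eqref{rec} gives the second.
\end{proof}

Next we measure, in $L^1$, the oscillation of $f_n$ along stable leaves.

\begin{lem}\label{stable}
If $0<r\le1$ and $h\in H_r^-$, then $\|\tau_hf_n-f_n\|_1\lesssim r^{1/2}V_n$.
\end{lem}

\begin{proof}
The left side is twice the measure of the set of $x\in S_n$ with $hx\notin S_n$. For such $x$ there is $i<n$ with $a^ihx\notin K$. As $a^iha^{-i}\in G_\delta$ with $\delta:=r\theta^i$, we get $a^ix\in\partial_\delta K\cap S_{n-i}$.

Let $\ell\ge0$ be least with $\theta^\ell\le\delta$. Then $Q_\ell\,\partial_\delta K\subset\partial_{2\delta}K$. Lemma~\ref{avg}(a), (K2) and \eqref{V} give
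$$
\mu(\partial_\delta K\cap S_{n-i})\le2L\delta M_{n-i-\ell}\lesssim\delta^{1-\gamma/\chi_0}e^{\gamma i}V_n\le r^{1/2}\theta^{i/2}V_n .
$$
Sum over $i$.
\end{proof}

For $\omega\in C_c^\infty(\fg)$ and $\delta>0$ put
$$
J^\omega_\delta\vp(x):=\int_\fg\vp(\exp(\delta v)x)\,\omega(v)\,dv .
$$
We shall use only three fixed functions $\omega$, so we let constants depend on $\omega$. Part (b) of the next lemma says that averaging along $N$ damps the oscillations of $f_n$ at scale $\delta$.

\begin{lem}\label{freq}
There are $\alpha,b\in(0,1]$, independent of $\omega$, with the following properties. Let $\delta>0$ be small enough in terms of $\omega$, and put $\Theta:=\delta^{-\gamma/\chi_0}V_n$.
\begin{itemize}
\item[(a)] $\|J^\omega_\delta f_n\|_\infty\le C\Theta$ and $\|J^\omega_\delta f_n\|_{\Lip}\le C\delta^{-1}\Theta$.
\item[(b)] If $\int\omega=0$ and $r=\delta^b$, then $\|E_rJ_\delta^\omega f_n\|_1\lesssim\delta^\alpha\Theta$.
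\end{itemize}
\end{lem}

\begin{proof}
(a) The kernel of $J^\omega_\delta$ on $G$ is supported in $G_{C\delta}$. It is bounded by $C\delta^{-\dim G}$, and its first derivatives are bounded by $C\delta^{-\dim G-1}$. Let $\ell$ be least with $\theta^\ell\le\delta$. By \eqref{V} and Lemma~\ref{avg}(c), for every $x$,
$$
\int_{G_{C\delta}}f_n(gx)\,dg\le\vol(Q_\ell G_{C\delta})M_{n-\ell}\le C\delta^{\dim G}\Theta .
$$
Both bounds follow.

(b) Put $\Phi:=J_\delta^\omega f_n$. Then
$$
\|E_r\Phi\|_1\le\|\Phi-F_r\Phi\|_1+\|E_rF_r\Phi\|_2 .
$$
For $h\in H_r^-$ we have $\tau_hJ^\omega_\delta=J_\delta^{\omega\circ\Ad h}\tau_h$ and $\int|\omega\circ\Ad h-\omega|\le Cr$. So Lemma~\ref{stable} gives
$$
\|\Phi-F_r\Phi\|_1\le\sup_{h\in H^-_r}\|\tau_h\Phi-\Phi\|_1\lesssim rm_n+r^{1/2}V_n\lesssim r^{1/2}\Theta .
$$

Let $\mathcal T:=F_rE_r^2F_r=(E_rF_r)^*E_rF_r$. Since $\int\omega=0$,
$$
\Phi=\int(\tau_{\exp\delta v}f_n-f_n)\,\omega(v)\,dv .
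$$
Lemma~\ref{smooth} therefore gives $\|\mathcal T^p\Phi\|_1\le Cr^{-C_0}\delta^\beta m_n$. Apply Jensen's inequality to the spectral measure of $\mathcal T$, and then use (a):
$$
\|E_rF_r\Phi\|_2^2=\langle\mathcal T\Phi,\Phi\rangle\le\langle\mathcal T^p\Phi,\Phi\rangle^{1/p}\|\Phi\|_2^{2-2/p}\le C(r^{-C_0}\delta^\beta)^{1/p}\Theta^2 .
$$
Take $b:=\min(1,\beta/(2C_0))$ and $\alpha:=\min(b/2,\beta/(4p))$.
\end{proof}

\section{Singular Perturbations II: Stability of Equidistribution}\label{S4}

With $\eta$ from Lemma~\ref{Neq} and $\alpha,b$ from Lemma~\ref{freq}, we now fix
\begin{equation}\label{gamma}
\beta_0:=\tfrac14\min(\alpha,\,b\chi_0/\chi),\qquad \gamma:=\beta_0\min(\chi_0,\,\eta/2).
\end{equation}
Note that $\gamma$ does not depend on $K$ or $L$. The central estimate of the paper extends Lemma~\ref{Neq} to the functions $f_n$.

\begin{thm}\label{stab}
For every $L$-regular $K$, every test measure $\nu$ and all $n,s\ge0$,
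$$
\|E(f_n\circ a^s)-m_n\|_{L^2(\nu)}\lesssim e^{-2\gamma s}V_n .
$$
\end{thm}

\begin{proof}
Fix a smooth compactly supported probability density $\omega_1$ on $\fg$. Let $\omega_2$ be the density of its image under the linear map $e^{-\eta}\Ad(a^{-1})$, and let $\omega_0:=\omega_2-\omega_1$. Write $J^i_\delta:=J^{\omega_i}_\delta$. Put
$$
\delta_k:=\delta_*e^{-\eta(s+k)},
$$
where the constant $\delta_*\le1$ is so small that Lemma~\ref{freq} applies to all three functions. Then
\begin{equation}\label{conj}
(J^1_{\delta_{k+1}}\vp)\circ a=J^2_{\delta_k}(\vp\circ a),\qquad e^{-c_0(s+k)}\le e^{-2\eta(s+k)}\le C\delta_k^2 .
\end{equation}
For $0\le k\le n$ define
$$
f_{n,k}:=\mathcal L^kJ^1_{\delta_k}f_{n-k}=f_k\cdot(J^1_{\delta_k}f_{n-k})\circ a^k .
$$
Thus the first $k$ constraints are kept and the later ones are mollified. We have $f_{n,n}=f_n$. We estimate $f_{n,0}$ and the successive differences.

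\smallskip
\emph{The initial term.} The function $f_{n,0}=J^1_{\delta_0}f_n$ has mean $m_n$. By Lemmas~\ref{Neq} and \ref{freq}(a), and by \eqref{gamma},
\begin{equation}\label{first}
\|E(f_{n,0}\circ a^s)-m_n\|_{L^2(\nu)}\lesssim\delta_0^{1-\gamma/\chi_0}V_n\le\delta_0^{\beta_0}V_n\le e^{-2\gamma s}V_n .
\end{equation}

\smallskip
\emph{The differences.} Fix $0\le k<n$ and put
$$
\delta:=\delta_k,\qquad r:=\delta^b,\qquad\Theta:=\delta^{-\gamma/\chi_0}V_{n-k},\qquad\Phi:=J^0_\delta f_{n-k}.
$$
By \eqref{conj}, $f_{n,k+1}-f_{n,k}=f_k\cdot R\circ a^k$, where
$$
R:=1_K\,J^2_\delta(f_{n-k-1}\circ a)-J^1_\delta f_{n-k}.
$$
By \eqref{conj} and Lemma~\ref{freq}(a), both $|R|$ and $|\Phi|$ are at most $C\Theta$. Abbreviate $[\vp]:=\|E(\vp\circ a^s)\|_{L^2(\nu)}$. This is a seminorm, and $[\vp]^2\le\nu^s(\vp^2)$. We bound $[f_k\cdot R\circ a^k]$ in four steps.

First we replace $R$ by $\Phi$. If $x\notin\partial_{C\delta}K$, then $1_K$ is constant on $G_{C\delta}x$. Since $f_{n-k}=1_K\cdot f_{n-k-1}\circ a$, this gives $R(x)=\Phi(x)$. By (K2), the indicator function of $\partial_{C\delta}K$ has a majorant with mean $\lesssim\delta$ and Lipschitz norm at most $2/\delta$. By \eqref{nus} and \eqref{conj},
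\begin{equation}\label{e1}
[f_k\cdot(R-\Phi)\circ a^k]^2\le C\Theta^2\nu^{s+k}(\partial_{C\delta}K)\lesssim\delta\Theta^2 .
\end{equation}

Second, we insert a short average along $N$. Let $E':=E_{re^{-\chi k}}$. By \eqref{Er},
\begin{equation}\label{e2}
[f_k\cdot\Phi\circ a^k-E'(f_k\cdot\Phi\circ a^k)]\le Cr\Theta .
\end{equation}

Third, we move $f_k$ outside this average. Let $\ell:=\lfloor\chi^{-1}\log(1/r)\rfloor$, so that $N_{re^{-\chi k}}\subset Q_{k+\ell}$. If $x\notin\Delta_{k,\ell}$, then $f_k$ is constant on $Q_{k+\ell}x$. Hence $E'(f_k\cdot\Phi\circ a^k)=f_k\cdot(E_r\Phi)\circ a^k$ outside $\Delta_{k,\ell}$. By \eqref{nus} and Lemma~\ref{bdry},
\begin{equation}\label{e3}
[E'(f_k\cdot\Phi\circ a^k)-f_k\cdot(E_r\Phi)\circ a^k]^2\le C\Theta^2\|\Delta_{k,\ell}\|_*\lesssim r^{\chi_0/\chi}\Theta^2 .
\end{equation}

Finally, we drop $f_k$ and use equidistribution. We have $\|E_r\Phi\|_{\Lip}\le C\delta^{-1}\Theta$. By \eqref{nus}, \eqref{conj} and Lemma~\ref{freq}(b),
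\begin{equation}\label{e4}
[f_k\cdot(E_r\Phi)\circ a^k]^2\le C\Theta\,\nu^{s+k}(|E_r\Phi|)\lesssim\Theta\big(\|E_r\Phi\|_1+\delta\Theta\big)\lesssim\delta^\alpha\Theta^2 .
\end{equation}

Combining \eqref{e1}--\eqref{e4} with \eqref{gamma} and \eqref{V}, we obtain
$$
[f_{n,k+1}-f_{n,k}]\lesssim\delta_k^{2\beta_0}\Theta\le\delta_k^{\beta_0}V_{n-k}\le e^{-2\gamma(s+k)}e^{\gamma k}V_n .
$$
Summing over $k$ and adding \eqref{first} proves the theorem.
\end{proof}

The quantity $V_n$ in the error term can now be bounded in terms of Haar measure alone.

\begin{cor}\label{VL}
There is an integer $s_0=O(\log L)$, $s_0\ge1$, such that $V_n\le C\Lambda_{n-s_0}\lesssim\Lambda_n$ for all $n$.
\end{cor}

\begin{proof}
Let $n\ge0$ and $s\ge1$. If $\nu_y(S_{n+s})>0$, then $y\in QK$. For every $\vp\ge0$ we have $\int_Q\vp(uy)\,du\le\int_{QQ}E\vp(uy)\,du$. Apply this to $\vp=f_n\circ a^s\ge f_{n+s}$, cover $QQ$ by boundedly many right translates of $Q$, and use Theorem~\ref{stab}. This gives
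$$
M_{n+s}\le Cm_n+CL^Ce^{-2\gamma s}V_n .
$$
Choose $s=s_0$ so that the last term is at most $\frac12e^{-\gamma s}V_n\le\frac12V_{n+s}$. Then
$$
M_n\le Cm_{n-s_0}+\tfrac12V_n
$$
for $n\ge s_0$, and trivially also for $n<s_0$. Replace $n$ by $n-k$, multiply by $e^{-\gamma k}$, and take the supremum over $k\ge0$. By \eqref{V} we get $V_n\le C\Lambda_{n-s_0}+\frac12V_n$.
\end{proof}

\begin{cor}\label{mix}
If $W$ belongs to the algebra generated by $K,a^{-1}K,\dots,a^{-k}K$, then for all $t\ge0$ and all $n$,
$$
|\mu(W\cap a^{-k-t}S_n)-\mu(W)m_n|\lesssim e^{-\gamma t}\Lambda_n .
$$
\end{cor}

\begin{proof}
We may assume $n\ge0$. Put $\ell:=k+\lfloor t/2\rfloor$, $E':=E_{e^{-\chi\ell}}$ and $\vp:=f_n\circ a^{k+t}$. By \eqref{Er} and Theorem~\ref{stab} with $\nu=\mu$, we have $\|E'\vp-m_n\|_2\lesssim e^{-\gamma t}V_n$.

The set $Z:=\bigcup_{i\le k}a^{-i}\partial_{e^{-\chi(\ell-i)}}K$ has measure $\lesssim e^{-\chi t/2}$. If $x\notin Z$, then $1_W$ is constant on $N_{e^{-\chi\ell}}x$. Hence $|E'(1_W\vp)-1_WE'\vp|\le1_ZE'\vp$. Integrating, we get
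$$
|\mu(1_W\vp)-\mu(W)m_n|\le2\|E'\vp-m_n\|_2+\mu(Z)m_n .
$$
Now apply Corollary~\ref{VL}.
\end{proof}

\section{An Asymptotic Formula for the Escape Rate}\label{S5}

In this section the hole $A:=X\sms K$ is small. Put
$$
\e:=\mu(A),\qquad t:=\lceil C_1\log L\rceil,\qquad \e_*:=\mu(A\cap a^{-1}S_t).
$$
Thus $\e_*$ is the measure of the set of points of the hole that do not return to it within $t$ steps. The constant $C_1$ is taken so large that $t\ge\max(\ell_0,s_0)$, and that each of the finitely many bounds of the form $\lesssim e^{-\gamma t}$ used below is at most $L^{-3}$. We call the hole \emph{small} if
$$
1/L\le\e\quad\text{and}\quad\e t\le c_1,
$$
where $c_1>0$ is a sufficiently small constant, chosen after $C_1$.

\begin{lem}\label{slow}
If the hole is small, then $m_{n+1}\ge(1-3\e)m_n$ and $\Lambda_n=m_n$ for all $n$. Moreover, for $0\le j\le3t$,
$$
m_{n-j}=(1+O(\e t))m_n\quad\text{and}\quad V_{n-j}\le Cm_n .
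$$
\end{lem}

\begin{proof}
The first inequality is clear for $n\le0$. Suppose it holds for all indices less than $n$. As $1-3\e\ge e^{-\gamma}$, we then have $\Lambda_k=m_k$ for all $k\le n$. By invariance of $\mu$ and Corollary~\ref{mix},
\begin{equation}\label{loss}
m_n-m_{n+1}=\mu(A\cap a^{-1}S_n)\le\mu(A\cap a^{-t}S_{n+1-t})\le(\e+\e^3)m_{n+1-t}.
\end{equation}
This is at most $2\e(1-3\e)^{-t}m_n\le3\e m_n$, which closes the induction. The other claims follow from this and Corollary~\ref{VL}.
\end{proof}

\begin{prop}\label{asym}
If the hole is small, then $\rho=\e_*+O(\e^2\log L)$.
\end{prop}

\begin{proof}
Let $W:=A\cap a^{-1}S_t$ and $n\ge2t$. By the equality in \eqref{loss},
$$
m_n-m_{n+1}=\mu(W\cap a^{-t-1}S_{n-t}).
$$
Note that $a^{-t-1}S_{n-t}\subset a^{-2t}S_{n+1-2t}$. Corollary~\ref{mix}, applied to $W$, gives
$$
m_n-m_{n+1}\le(\e_*+\e^3)m_{n+1-2t}.
$$
Applied to $A$ and to $A\sms W$, it gives
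$$
m_n-m_{n+1}\ge(\e-\e^3)m_{n-t}-(\e-\e_*+\e^3)m_{n+1-2t}.
$$
By Lemma~\ref{slow}, $m_{n+1}/m_n=1-\e_*+O(\e^2t)$ for all $n\ge2t$. Take logarithms and average over $n$.
\end{proof}

The number $e^{-\rho}$ behaves like a simple leading eigenvalue, in the following sense. It is important that the constant does not depend on $L$.

\begin{prop}\label{pure}
If the hole is small, then $C^{-1}e^{-\rho n}\le m_n\le2e^{-\rho n}$ for all $n\ge0$.
\end{prop}

\begin{proof}
By Fekete's lemma it is enough to show that $\frac12m_km_n\le m_{k+n}\le Cm_km_n$ for $k,n\ge1$. The upper bound follows from Lemmas~\ref{avg}(a), \ref{bdry} and \ref{slow}:
$$
m_{k+n}\le\mu(Q_kS_k)M_n\le2V_{k-\ell_0}V_n\le Cm_km_n .
$$

For the lower bound we first leave a gap of length $t$. By Lemma~\ref{bdry} there is $s=O(\log L)$, independent of $C_1$, with $\mu(\Delta_{k,s})\le m_k/4$. Put $j:=k+s+\ell_*$. If $x\in S_k\sms\Delta_{k,s}$, then $Q_jQ_jx\subset S_k$. Averaging along $Q_j$ and $N_{e^{-\chi j}}$ preserves $\mu$, so
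$$
\mu(S_k\cap a^{-k-t}S_n)\ge\int_{S_k\sms\Delta_{k,s}}\nu_{a^jx}\big(E(f_n\circ a^{t-s-\ell_*})\big)\,d\mu(x).
$$
Here $\inj(a^jx)\ge L^{-C}$, because $a^{k-1}x\in K$. By Theorem~\ref{stab}, with $L^C$ in place of $L$, the integrand is at least $\frac34m_n$. Hence
\begin{equation}\label{gap}
\mu(S_k\cap a^{-k-t}S_n)\ge\tfrac9{16}m_km_n .
\end{equation}

It remains to remove the points that enter the hole during the gap. Let $k\le i<k+t$ and $W_i:=S_k\cap a^{-i}A$. By \eqref{V} and Lemmas~\ref{avg}(a) and \ref{slow},
$$
\mu(W_i\cap a^{-k-t}S_n)\le\mu(Q_{k+2t}W_i)M_{n-t}\le C\mu(Q_{k+2t}W_i)\,m_n .
$$
Choose $0\le\psi\le1$ equal to $1$ on $G_{L^{-2}}A$, vanishing outside $A\cup\partial_{2L^{-2}}K$, and with $\|\psi\|_{\Lip}\le2L^2$. Then $\mu(\psi)\le3\e$. As $\theta^t\le L^{-2}$, we have $\psi\circ a^i=1$ on $Q_{k+2t}W_i$.

If $k\le t$, this gives $\mu(Q_{k+2t}W_i)\le3\e\le C\e m_k$. If $k>t$, put $l:=k-t$. Then $Q_{k+2t}W_i\subset Q_lS_l$, and Lemma~\ref{avg}(a) gives
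$$
\mu(Q_{k+2t}W_i)\le\int_{Q_lQ_lS_l}\nu_{a^lx}(\psi\circ a^{i-l})\,d\mu(x)\le4\e\cdot2V_{l-\ell_0}\le C\e m_k .
$$
In the second inequality we used Lemma~\ref{bdry} and \eqref{EE}, noting that $a^lx\in QQaK$ and $i-l\ge t$.

Subtracting these $t$ contributions from \eqref{gap}, we obtain
$$
m_{k+n}\ge m_{k+t+n}\ge\big(\tfrac9{16}-C\e t\big)m_km_n\ge\tfrac12m_km_n .
$$
This is the required lower bound.
\end{proof}

\part{Escape Rates and Dimension}

\section{Survivor Sets; Hausdorff Dimension}\label{S6}

In this section $K$ is a fixed compact set with thin boundary and $\rho<\gamma$. The hole need not be small in the sense of Section~\ref{S5}. By \eqref{rho} and Corollary~\ref{VL},
\begin{equation}\label{Vdecay}
\sup_{n\ge0}e^{\rho_-n}V_n<\infty\quad\text{for every }\rho_-<\rho .
\end{equation}
For $y\in X$, compact $U\subset P$ and $0\le n\le\infty$, put
$$
S_n(U,y):=\{u\in U:uy\in S_n\}.
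$$
These sets are compact. We start with the upper bounds.

\begin{prop}\label{upper}
$\overline{\BD}(S_\infty(U,y))\le D-\rho/\chi$ and $\overline{\BD}(S_\infty)\le\dim X-\rho/\chi$.
\end{prop}

\begin{proof}
Let $r=e^{-\chi n}$. By \eqref{Qk}, the set $Q_nS_\infty(U,y)$ contains the $cr$-neighborhood of $S_\infty(U,y)$, for some $c=c(U)>0$. By Lemma~\ref{bdry}, its measure is at most a constant times $V_n$. Together with \eqref{Vdecay}, this proves the first bound.

For the second it is likewise enough to show that $\mu(G_rS_\infty)\lesssim V_n$. Let $x\in G_rS_\infty\sms S_n$, and let $i<n$ be least with $a^ix\notin K$. Then $x\in S_i\cap a^{-i}\partial_\delta K$, where $\delta:=e^{-\chi(n-i)}$. Put $j:=\lceil2c_0^{-1}\log(1/\delta)\rceil$. We claim that
$$
\mu(S_i\cap a^{-i}\partial_\delta K)\lesssim\delta V_{i-j}.
$$
For $i\le j$ this is (K2). For $i>j$, take a majorant $\psi$ of $1_{\partial_\delta K}$ with $\mu(\psi)\lesssim\delta$ and $\|\psi\|_{\Lip}\le2/\delta$. Apply Lemma~\ref{avg}(a) with $k=i-j$, $W=S_k$ and $\vp=\psi\circ a^j$. The claim then follows from \eqref{EE} and Lemma~\ref{bdry}.

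Since $\gamma\le\min(c_0/8,\chi/4)$, \eqref{V} gives $\delta V_{i-j}\le C\delta^{1/2}V_n$. Summing over $i$ and adding $m_n$ finishes the proof.
\end{proof}

The lower bound uses the $L^2$ nature of Theorem~\ref{stab}.

\begin{prop}\label{lower}
Suppose there is $c>0$ such that $\Leb S_n(U,y)\ge cm_n$ for all large $n$ with $\Lambda_n=m_n$. Then $\HD(S_\infty(U,y))\ge D-\rho/\chi$.
\end{prop}

\begin{proof}
Fix $\rho_-<\rho<\rho_+<\gamma$. In this proof, $C'$ denotes constants that are independent of $n$ and $k$.

The sequence $e^{\rho_+n}m_n$ is unbounded, so infinitely many of its terms exceed all the earlier ones. For these $n$ and all $k\ge0$ we have $m_{n-k}\le e^{\rho_+k}m_n$. Hence $\Lambda_n=m_n$ and, by Corollary~\ref{VL},
\begin{equation}\label{record}
V_{n-k}\le C'\Lambda_{n-k}\le C'e^{\rho_+k}m_n .
\end{equation}
For large $n$ of this kind, let $\sigma_n$ be normalized Lebesgue measure on $S_n(U,y)\subset\fp$. Let $\sigma$ be a weak limit point of these measures. It is a probability measure on $S_\infty(U,y)$.

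Let $0\le k<n$ and $r=e^{-\chi k}$. Since $N_r\subset Q_k$,
$$
E_rf_n\le1_{Q_kS_k}\cdot(Ef_{n-k})\circ a^k .
$$
The function $Ef_{n-k}$ vanishes outside $QK$. So Theorem~\ref{stab} with $s=0$ gives $\|(Ef_{n-k})^2\|_*\le C'V_{n-k}^2$. By Lemmas~\ref{avg}(b) and \ref{bdry}, and then by \eqref{Vdecay} and \eqref{record},
\begin{equation}\label{energy}
\int_{QU}\big(E_rf_n(uy)\big)^2du\le C'V_kV_{n-k}^2\le C'e^{(2\rho_+-\rho_-)k}m_n^2 .
\end{equation}

Let $\sigma_n'$ be the convolution of $\sigma_n$ with the probability measure on $N_r$ that defines $E_r$. Its density $g$ is at most $1_{QU}(u)E_rf_n(uy)/(cm_n)$. The convolution moves points by at most $r$, so
$$
(\sigma_n\times\sigma_n)\{\|v-v'\|<r\}\le(\sigma_n'\times\sigma_n')\{\|v-v'\|<3r\}\le Cr^D\int g^2 .
$$
By \eqref{energy}, this is at most $C'r^h$, where $h:=D-(2\rho_+-\rho_-)/\chi$. The set $\{\|v-v'\|<r\}$ is open, so the same bound holds for $\sigma$, for every $k\ge0$.

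Consequently $\iint\|v-v'\|^{-h'}d\sigma\,d\sigma<\infty$ whenever $0<h'<h$. By the energy criterion \cite[Chapter 8]{Ma}, $\HD(S_\infty(U,y))\ge h$. Let $\rho_\pm\to\rho$.
\end{proof}

Let $\widetilde S:=\bigcup_{s\ge0}a^{-s}S_\infty$ be the set of points that eventually avoid the hole.

\begin{thm}\label{leaf}
For every $x\in X$, the set $\{u\in P:ux\in\widetilde S\}$ has Hausdorff and packing dimension $D-\rho/\chi$.
\end{thm}

\begin{proof}
This set is a countable union of sets of the form $a^{-s}S_\infty(U,a^sx)a^s$. By Proposition~\ref{upper}, its packing dimension is at most $D-\rho/\chi$.

Increase $L$ so that $\nu_x$ is a test measure. By Theorem~\ref{stab} and Corollary~\ref{VL}, there is $s$ such that $\nu_x(E(f_n\circ a^s))\ge m_n/2$ whenever $\Lambda_n=m_n$. The left side is at most $C\int_{QQ}f_n(a^sux)\,du$. Hence Proposition~\ref{lower} applies with $U=a^sQQa^{-s}$ and $y=a^sx$.
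\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $P=H^+$. The upper bound is in Proposition~\ref{upper}. Let $\Sigma\subset X$ be a small disk of dimension $\dim X-D$ transversal to the $P$-orbits. The map $\Sigma\times P\to X$, $(x,u)\mapsto ux$, is a local diffeomorphism. By Theorem~\ref{leaf}, the preimage of $\widetilde S$ meets every fiber $\{x\}\times P$ in a set of dimension $D-\rho/\chi$. The slicing inequality \cite[Theorem 7.7]{Ma} implies that the dimension of such a set is at least the dimension of the base plus that of the fibers. Thus $\HD(S_\infty)=\HD(\widetilde S)\ge\dim X-\rho/\chi$.
\end{proof}

\part{Applications: Diophantine Approximation and Compact Quotients}

\section{Escape Rates for Weighted Badly Approximable Matrices}\label{S7}

We prove Theorem~\ref{A} through the weighted form of Dani's correspondence \cite{Da,Kl}. Let $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$, so that $X$ is the space of unimodular lattices in $\R^d$. Put
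$$
a=\diag(e^{w_1},\dots,e^{w_{d_1}},e^{-w_{d_1+1}},\dots,e^{-w_d}),\qquad
P=\Big\{u_Y=\begin{pmatrix}\mathrm{Id}&Y\\0&\mathrm{Id}\end{pmatrix}\Big\}.
$$
Then $D=d_1d_2$. The eigenvalues of $\ad\xi$ on $\fp$ are $w_i+w_j$ with $i\le d_1<j$. Every other positive eigenvalue is a difference of two weights. So the top eigenvalue is the number $\chi$ of Theorem~\ref{A}, and $\fn\subset\fp$. By Fact~\ref{EEP}, all our results apply.

We shall use the mean value formulas of Siegel \cite{Sie} and Rogers \cite{Ro}.

\begin{fact}\label{SR}
Let $d\ge3$ and let $\Omega_1,\Omega_2\subset\R^d$ be Borel sets. The $\mu$-mean number of primitive lattice vectors in $\Omega_1$ is $\vol(\Omega_1)/\zeta(d)$. The mean number of pairs $(v,v')\in\Omega_1\times\Omega_2$ of primitive vectors with $v'\ne\pm v$ is $\vol(\Omega_1)\vol(\Omega_2)/\zeta(d)^2$.
\end{fact}

Fix $c\in(1/e,1)$ such that $ce^k\ne\|q\|_-$ for all $k\in\Z$ and $q\in\Z^{d_2}$. For small $\kappa>0$ let
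$$
\Omega:=\{(p,q)\in\R^d:\ \|p\|_+\|q\|_-<\kappa,\ c<\|q\|_-<ce\},\qquad
\Omega':=\Omega\cup\{v:|v|<\kappa\}.
$$
The sets $\{\|p\|_+<x\}$ and $\{\|q\|_-<x\}$ have volumes $2^{d_1}x$ and $2^{d_2}x$. Therefore $\vol\Omega=2^d\kappa$.

Let $K=K_\kappa$ be the set of lattices with no primitive vector in $\Omega'$. It is closed, and it is compact by Mahler's criterion.

\begin{lem}\label{dani}
For $n\ge0$, we have $u_Y\Z^d\in S_n$ if and only if \eqref{dioph} has no solution with $\|q\|_-<ce^n$. Moreover,
$$
\Bad(\kappa)=\{Y:u_Y\Z^d\in S_\infty\}\subset\Bad^*(\kappa)\subset\{Y:u_Y\Z^d\in\widetilde S\}.
$$
\end{lem}

\begin{proof}
The map $a$ multiplies $\|\cdot\|_+$ by $e$ and divides $\|\cdot\|_-$ by $e$. Let $k\ge0$, let $(p,q)\in\Z^d\sms\{0\}$, and put $v:=a^k(Yq+p,q)$. Then $v\in\Omega$ exactly when $(p,q)$ solves \eqref{dioph} and $ce^k<\|q\|_-<ce^{k+1}$. If $|v|<\kappa$, then $q\ne0$, and $(p,q)$ solves \eqref{dioph} with $\|q\|_-<\kappa e^k$. Conversely, each solution is a multiple of a primitive solution, and the latter lies in one of the above ranges by the choice of $c$. This proves everything except the last inclusion.

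If $Y\in\Bad^*(\kappa)$, each of the finitely many solutions has $Yq+p\neq0$, since otherwise all its multiples would be solutions. The corresponding vectors $v$ therefore leave the bounded set $\Omega'$ for good as $k\to\infty$.
\end{proof}

\begin{lem}\label{reg}
The set $K_\kappa$ is $L$-regular with $L=C\kappa^{-d}$.
\end{lem}

\begin{proof}
Lattices in $K$ have no nonzero vector shorter than $\kappa$. Their injectivity radius is thus at least $\kappa^d/C$, by \cite[Proposition 3.5]{KM2}. This is (K1). In the other two conditions we may assume $r\le1$.

A lattice in $\partial_rK$ has a primitive vector within distance $Cr$ of $\partial\Omega'$. This boundary is bounded. It lies in the union of the sphere $|v|=\kappa$, finitely many hyperplanes $q_j=\mathrm{const}$, and the graphs $p_i=\pm(\kappa/\|q\|_-)^{w_i}$ over $c\le\|q\|_-\le ce$. These graphs are Lipschitz, uniformly in $\kappa$. So the $Cr$-neighborhood of $\partial\Omega'$ has volume $O(r)$, and (K2) follows from Fact~\ref{SR}.

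For (K3), let $y\in X$ be such that $Qy$ meets $\partial^P_rK$. Then $y\in QQK$, so only $O(\kappa^{-d})$ vectors of $y$ can be moved into $\Omega'$ by an element of $QQ$. For each such vector $(p,q)$, the set $\{Y:(p+Yq,q)\in\Omega'\}$ is a union of two convex sets. If $u_Y\in Q$ and $u_Yy\in\partial_r^PK$, then $Y$ is within distance $r$ of the boundary of one of these convex sets. The $r$-neighborhood of the boundary of a convex set meets the unit ball in volume $O(r)$. Hence $\nu_y(\partial^P_rK)\le C\kappa^{-d}r$.
\end{proof}

\begin{lem}\label{eps}
For small $\kappa$ the hole is small, and both $\e$ and $\e_*$ are equal to
$$
\frac{2^{d-1}}{\zeta(d)}\,\kappa+O\Big(\kappa^2\log\frac1\kappa\Big).
$$
\end{lem}

\begin{proof}
The lattices with a nonzero vector shorter than $\kappa$ have measure $O(\kappa^d)$. Let $Z$ be the number of pairs $\pm v$ of primitive vectors in $\Omega$. We have $Z-Z(Z-1)/2\le1_{\{Z\ge1\}}\le Z$, so Fact~\ref{SR} gives $\e=2^{d-1}\kappa/\zeta(d)+O(\kappa^2)$. As $t=O(\log(1/\kappa))$, the hole is small.

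For $i\ge1$ the symmetric sets $\Omega$ and $a^{-i}\Omega$ are disjoint. By Fact~\ref{SR} again, $\mu(A\cap a^{-i}A)=O(\kappa^2)$. Thus $0\le\e-\e_*\le Ct\kappa^2$.
\end{proof}

It remains to check that the hole does not remove too much of the particular orbit $P\Z^d$ before equidistribution sets in.

\begin{lem}\label{start}
For small $\kappa$ and all $n\ge0$,
$$
C^{-1}m_n\le\Leb\{Y\in I:u_Y\Z^d\in S_n\}\le Cm_n .
$$
\end{lem}

\begin{proof}
The upper bound follows from $M_n\le Cm_n$, which is in Lemma~\ref{slow}.

For the lower bound let $y=\Z^d$ and $\hat\nu:=\nu_y(E\,\cdot)$. For $\vp\ge0$ we have $\hat\nu(\vp)\le C\int_{QQ}\vp(uy)\,du$. Theorem~\ref{stab} gives $\hat\nu(a^{-t}S_n)\ge m_n/2$. Put $W:=X\sms S_t$. Then
$$
a^{-t}S_n\sms S_{n+t}\subset W\cap a^{-2t}S_{n-t},\qquad Q_{2t}W\subset W\cup\Delta_{t,t}.
$$
By Lemmas~\ref{avg}(b) and \ref{slow},
$$
\hat\nu(a^{-t}S_n\sms S_{n+t})\le Cm_n\big(\Leb\{u\in QQQ:uy\in W\}+\|\Delta_{t,t}\|_*\big).
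$$

By Lemma~\ref{bdry}, $\|\Delta_{t,t}\|_*\le L^{-3}\le\kappa$. The lattice $u_Y\Z^d$ depends only on $Y$ modulo $1$, and for $q\ne0$ the map $Y\mapsto Yq$ modulo $1$ sends Haar measure to Haar measure. So Lemma~\ref{dani} gives
$$
\Leb\{u\in QQQ:uy\in W\}\le C\sum_{0<\|q\|_-<e^t}\frac\kappa{\|q\|_-}\le C\kappa t,
$$
since for $R\ge1$ at most $3^{d_2}R$ integer vectors satisfy $\|q\|_-\le R$.

Hence $\hat\nu(S_n)\ge\hat\nu(S_{n+t})\ge m_n/4$ for small $\kappa$. Periodicity in $Y$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\rho(\kappa)$ be the escape rate of $K_\kappa$. Part (c) follows from Proposition~\ref{asym} and Lemmas~\ref{reg} and \ref{eps}. In particular $0<\rho(\kappa)<\gamma$ for small $\kappa$. Part (a) follows from Lemmas~\ref{dani} and \ref{start} and Proposition~\ref{pure}.

By Lemmas~\ref{dani} and \ref{start} and Proposition~\ref{lower}, $\HD(\Bad(\kappa)\cap I)\ge D-\rho(\kappa)/\chi$. Proposition~\ref{upper} gives the matching upper bound for the upper box dimension of this set. Lemma~\ref{dani} and Theorem~\ref{leaf} give the same upper bound for $\PD(\Bad^*(\kappa))$. This proves (b).

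Finally, Fact~\ref{SR} gives $\mu(K_\kappa\triangle K_{\kappa'})\le C|\kappa-\kappa'|$, so each $m_n$ is a continuous function of $\kappa$. By Proposition~\ref{pure},
$$
\Big|\rho(\kappa)+\frac1n\log m_n\Big|\le\frac Cn
$$
uniformly on $(0,\kappa_0)$. Thus $\rho$ is a uniform limit of continuous functions.
\end{proof}

\section{Escape Rates for Balls in Compact Quotients}\label{S8}

\begin{proof}[Proof of Corollary~\ref{Cor}]
Let $P=H^+$, $A=B(z,r)$ and $K=X\sms A$, with $r$ small. Then $\e$ is comparable to $r^{\dim X}$.

Conditions (K1) and (K2) hold with $L=C$. For (K3), choose $r_0>0$ so small that $v\mapsto\dist(\exp(v)x,z)^2$ is convex on $\{v\in\fp:\|v\|\le r_0\}$ whenever $\dist(x,z)\le2r_0$. Cover $Q$ by boundedly many sets $P_{r_0/2}u_j$. If $r<r_0$ and $y\in X$, the trace of $A$ in each chart $v\mapsto\exp(v)u_jy$, $\|v\|\le r_0$, is convex or empty. So (K3) also holds with $L=C$. We may therefore take $L=1/\e$, and the hole is small. By Proposition~\ref{asym} and Theorem~\ref{B},
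$$
\dim X-\HD(S_\infty)=\e_*/\chi+o(\e).
$$

It remains to find the limit of $\e_*/\e$. Fix a unit vector $v\in\fn$. Every orbit of the flow $\exp(\lambda v)$ spends time $O(r)$ in $A$ during each unit time interval. Averaging over $|\lambda|\le r$, we get for $i\ge1$
$$
\mu(A\cap a^{-i}A)\le\mu(B(z,2r))\sup_{x\in X}\frac{\Leb\{|\lambda|\le r:\exp(\lambda e^{\chi i}v)x\in A\}}{2r}\le C\e\,(e^{-\chi i}+r).
$$
So, for fixed $i_0$, returns at times $i_0<i\le t$ change $\e_*/\e$ by $O(e^{-\chi i_0}+r\log(1/r))$.

For small $r$, a return at a time $1\le i\le i_0$ is possible only if $a^iz=z$. If $z$ is not periodic, it follows that $\e_*/\e\to1$.

Suppose that $z$ has least period $p$. Then $a^{pk}\exp(v')z=\exp(\Ad(a^{pk})v')z$ for $v'\in\fg$. In these coordinates, rescaled by $1/r$, the hole converges to $\mathfrak B$. The function $k\mapsto\|\Ad(a^{pk})v'\|^2$ is convex. Hence a point of $\mathfrak B$ that returns to $\mathfrak B$ for some $k\ge1$ does so already for $k=1$. Letting $r\to0$ and then $i_0\to\infty$, we obtain
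$$
\frac{\e_*}\e\longrightarrow1-\frac{\vol(\mathfrak B\cap\Ad(a^{-p})\mathfrak B)}{\vol\mathfrak B},
$$
as required.
\end{proof}

\end{document}
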